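\documentclass[11pt, leqno]{article}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{\textbf{Theorem}}
\newtheorem{lem}{\textbf{Lemma}}
\newtheorem{df}{\textbf{Definition}}
\newtheorem{prop}{\textbf{Proposition}}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Hh}{\widehat{\mathcal{H}}}
\newcommand{\AF}{\mathcal{A}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\len}{\mathrm{length}}
\newcommand{\val}{\mathrm{val}}
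\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{\bf Level-Raising to the Steinberg Representation\\ for Algebraic Modular Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a reductive group over a totally real field which is compact at
infinity, and let $w\nmid\ell$ be a place where $G$ splits. We assume that
$G^{\der}$ splits over a CM extension in which $w$ splits. This is automatic
for inner forms of split groups, such as $G_2$, $F_4$, $E_7$ and $E_8$. We
prove an Ihara lemma in all degrees: the completed homology of the arithmetic
quotients of the building of $G_w$ satisfies the strict codimension
inequalities of Calegari and Emerton. It follows that every mod $\ell$
eigensystem in the cohomology of these quotients lifts, after raising the
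level at $\ell$, to an automorphic representation which is Steinberg at $w$.
We deduce level-raising theorems in arbitrary rank for representations induced
at $w$ from a maximal parabolic subgroup. For $G_2$ and for inner forms of
$\GSp(4)$ we prove the analogue of Ribet's theorem, from an unramified generic
component to a Steinberg component with no change of weight or of level
elsewhere, for self-dual representations of multiplicity one and almost all
$\ell$. The level-raising results require the norm of $w$ to have order greater
than the Coxeter number modulo $\ell$. Galois representations and Shimura
varieties are not used.
\end{abstract}

\section*{Introduction}

The model for the results below is due to Ribet [Rib].

\begin{thm}
Let $f$ be a newform of weight $2$ on $\Gamma_0(N)$ whose Galois
representation is irreducible modulo a place $\lambda|\ell$, where $\ell\geq5$.
Suppose $a_q(f)\equiv\pm(1+q)$ (mod $\lambda$) for a prime $q\nmid N\ell$.
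Then $f$ is congruent to an eigenform of weight $2$ and level $Nq$ whose
component at $q$ is a twist of the Steinberg representation.
\end{thm}

Following Taylor [Tay], Clozel [Clo] and Bella\"iche [Bel], Sorensen [So1]
took up this question for an arbitrary reductive group which is compact at
infinity. Given $\pi$, non-abelian modulo $\lambda$, with $\pi_w$ congruent to
the trivial representation, he finds a congruent $\tilde\pi$ having new
parahoric fixed vectors at $w$. In rank one, $\tilde\pi_w$ is then ramified.
For $\U(3)$ at a split place and for $\GSp(4)$ he shows that $\tilde\pi_w$ is
generic, but it might still be unramified. The goal one has in mind is the
Steinberg representation. In higher rank it has been reached for certain
classical groups, by way of Galois deformations or Shimura varieties. Here we
give a method which needs neither, and which applies to the exceptional
groups.

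\medskip

Let $F$ be totally real, with adeles $\A$. Let $G$ be a connected reductive
$F$-group such that $G^{\der}$ is absolutely almost simple and simply
connected. As in [So1], we assume $G_\infty\cap G(\A)^1$ is compact. Fix a
place $\lambda|\ell$ of $\bar\Q$ and a finite place $w\nmid\ell$ of $F$, of
norm $q$, such that $G_w$ is split. Let $r$ be the semisimple rank and $h$ the
Coxeter number. Two hypotheses will occur:

\begin{itemize}
\item[(E)] $G^{\der}$ splits over a totally imaginary quadratic extension
$E/F$ in which $w$ splits.
\item[(B)] The order of $q$ modulo $\ell$ is greater than $h$.
\end{itemize}

Hypothesis (E) always holds in types $A_1$, $B_n$, $C_n$, $E_7$, $E_8$, $F_4$
and $G_2$, and for the unitary groups of hermitian spaces
(Lemma \ref{split}).

Fix a compact open subgroup $K^w=\prod_{v\neq w}K_v=K_\ell K^{w,\ell}$ of
$G(\A^{\infty,w})$. We always assume it is \emph{$\ell$-neat}: no conjugate of
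$K^w$ contains an element of $G(F)$ of order $\ell$. This is automatic for
large $\ell$, and can be arranged by shrinking $K_\ell$. Let $I\subset G_w$ be
an Iwahori subgroup and put $G_w^0=G_w^{\der}I$.

\begin{df}
We write $\tilde\pi\equiv\pi$ (mod $\lambda$) if both representations have
$K^{w,\ell}$-fixed vectors, and the center of the integral Hecke algebra of
$K^{w,\ell}$ acts on them by congruent characters. We write $\pi_w\equiv\one$
(mod $\lambda$) if $\pi_w^I\neq0$, and the center of the integral Hecke
algebra of $(G_w^0,I)$ acts on $\pi_w^I$ and on the trivial representation by
congruent characters. We call $\pi$ \emph{Steinberg at $w$} if $\pi_w$ is an
unramified twist of the Steinberg representation.
\end{df}

For $\GL(2)$, the condition $\pi_w\equiv\one$ is Ribet's congruence.

Let $\BB$ be the Bruhat--Tits building of $G_w^{\der}$. For $U\subset K_\ell$
open, put
$$
X(U)=G(F)\backslash\big(\BB\times G(\A^\infty)/G_w^0UK^{w,\ell}\big).
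$$
This is a finite complex of dimension $r$. Its cochains are algebraic modular
forms of parahoric level at $w$, and its coboundary is made of degeneracy
maps. The combinatorial Ihara lemma of [Tay] and [So1] rests on the freeness
of the cohomology of a graph. For $r\geq2$ there can be torsion, and this is a
basic obstacle to level-raising. Our main theorem removes it.

\begin{thm}\label{lift}
Assume (E). A mod $\lambda$ system of Hecke eigenvalues away from $w\ell$
occurs in $H^*(X(U),\bar\F_\ell)$ for some $U$ if and only if it is the
reduction of that of an automorphic representation $\tilde\pi$ such that
\begin{itemize}
\item $\tilde\pi_\infty=\one$ and $\tilde\pi^{K^{w,\ell}}\neq0$,
\item $\tilde\pi$ is Steinberg at $w$.
\end{itemize}
\end{thm}

Nothing is assumed about the eigensystem, or about $\ell$ beyond $w\nmid\ell$.
The theorem follows from Theorem \ref{codim}, which says that for $i<r$ the
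completed homology of the tower $X(U)$ in degree $i$ has codimension greater
than $r-i$. This is the analogue for buildings of the inequality conjectured
by Calegari and Emerton [CE].

To raise the level, it remains to exhibit one nonzero cohomology class modulo
$\lambda$. We do this by computing a Reidemeister torsion.

\begin{thm}\label{corank}
Assume (E) and (B). Let $\pi$ be an automorphic representation of $G(\A)$ with
$\pi_\infty$ algebraic, $\pi^{K^w}\neq0$ and $\pi_w\equiv\one$ (mod
$\lambda$). Let $L$ be the Levi factor of a maximal proper parabolic subgroup
of $G_w$.
\begin{itemize}
\item[(a)] Suppose $\pi_w$ is a generic constituent of the representation
induced from an unramified twist of the Steinberg representation of $L$.
Suppose also that $\pi'_w$ is generic for every automorphic $\pi'\equiv\pi$
with $\pi'_\infty=\pi_\infty$, $\pi'^{K^w}\neq0$ and $\pi'_w\equiv\one$. Then
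there is an automorphic $\tilde\pi\equiv\pi$ (mod $\lambda$) which is
Steinberg at $w$.
\item[(b)] Suppose $\pi_w$ is an unramified constituent of the representation
induced from an unramified character of $L$. Then there is an automorphic
$\tilde\pi\equiv\pi$ (mod $\lambda$) such that $\tilde\pi_w^I\neq0$ and
$\tilde\pi_w$ is ramified.
\end{itemize}
\end{thm}

Arthur's conjectures predict that the second hypothesis in (a) always holds
when $\pi_\infty$ has regular highest weight. Part (b) covers the
Saito--Kurokawa forms and the non-generic endoscopic forms on $\U(3)$ which
motivated [So1]. Under (B), it supplies the ramification left open there.

In rank two we can start from a generic unramified component, and the level at
$\ell$ need not change.

\begin{thm}\label{ribet}
Suppose $G^{\der}$ is of type $G_2$ or $B_2$. Let $\pi$ be a self-dual
automorphic representation of multiplicity one with $\pi_\infty=\one$, and let
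$K=\prod K_v$ satisfy $\pi^K\neq0$. For all but finitely many $\ell$, and all
$\lambda|\ell$, the following holds. Let $w\nmid\ell$ be any place satisfying
(B) such that $G_w$ is split, $K_w$ is hyperspecial, $\pi_w$ is generic and
$\pi_w\equiv\one$ (mod $\lambda$). Then there is an automorphic $\tilde\pi$
with $\tilde\pi_\infty=\one$ and $\tilde\pi^{K^w}\neq0$ such that
\begin{itemize}
\item $\tilde\pi$ is Steinberg at $w$,
\item $\tilde\pi\equiv\pi$ (mod $\lambda$).
\end{itemize}
\end{thm}

The excluded primes do not depend on $w$. We do not prove the corresponding
statement for generic unramified $\pi_w$ when $r\geq3$. In section 6.4 we
reduce it to a genericity statement modulo $\lambda$, of the kind conjectured
for unitary groups by Clozel, Harris and Taylor [CHT].

\medskip

The closest earlier result is that of Thorne [Tho], who raises the level from
a sum of two Steinberg representations on a unitary group. The plan of first
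producing a class modulo $\lambda$, and then controlling torsion, is his. He
controls the torsion through Drinfeld uniformization and a vanishing theorem
for Shimura varieties. Automorphy lifting gives level-raising for unitary
groups and $\GSp(4)$ when the residual Galois representation is large [Gee],
[GG]. Cases of the conjecture of [CHT] are proved by Yang [Yan] and Boyer
[Boy]. For almost all $\ell$, ramified components were obtained in [Bel] for
$\U(3)$, assuming multiplicity one, and in [So2] for Saito--Kurokawa forms. We
know of no earlier theorem raising the level to the Steinberg representation,
at a place prime to $\ell$, on an exceptional group.

The proof of Theorem \ref{codim} lets $G^{\der}(F)$ act on the Tits building
of $G^{\der}(E)$. Compactness at infinity makes every parabolic subgroup
opposite to its conjugate. The stabilizers are therefore forms of Levi
subgroups, and their centers contain $w$-units of infinite order. The use of a
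Tits building whose stabilizers have infinite abelian normal subgroups comes
from the work of Ab\'ert, Bergeron, Fr\k{a}czyk and Gaboriau on non-uniform
lattices [ABFG]. Centers of Levi subgroups play a similar part for Bader and
Sauer [BS]. The last unit of codimension is gained by conjugating congruence
subgroups, an idea taken from Marshall [Mar]. The torsion identity of section
1 is an algebraic relative of the formulas of Calegari and Venkatesh [CV].

\section{The Abstract Setup and a Torsion Identity}

Fix an isomorphism $\C\simeq\bar\Q_\ell$ inducing $\lambda$. Let $\OO$ be the
ring of integers of a finite extension of $\Q_\ell$, enlarged whenever
convenient. We denote its uniformizer, valuation and residue field by
$\varpi$, $\val$ and $\F$.

\subsection{Cubes}

Let $\Delta$ be a set with $r$ elements, and let
$R=\OO[[x_\alpha:\alpha\in\Delta]]$. For $S\subset\Delta$ put
$x_S=\prod_{\alpha\in S}x_\alpha$. Let $B$ be the algebra of matrices
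$(a_{S',S})$, indexed by the subsets of $\Delta$, such that
$$
a_{S',S}\in x_{S\smallsetminus S'}R.
$$
A \emph{cube} is a $B$-module $M$ which is finitely generated over $\OO$. The
diagonal idempotents decompose it as $\bigoplus_S M_S$. For $\alpha\notin S$,
the matrices $E_{S\cup\alpha,S}$ and $x_\alpha E_{S,S\cup\alpha}$ give maps
$$
u_\alpha:M_S\to M_{S\cup\alpha},\qquad d_\alpha:M_{S\cup\alpha}\to M_S,
$$
whose composite in either order is $x_\alpha$. Maps with different indices
commute. With the usual signs, the $u_\alpha$ make the modules
$\bigoplus_{|S|=i}M_S$ into a cochain complex $\mathcal{U}(M)$, and the
$d_\alpha$ make them into a chain complex $\mathcal{D}(M)$. We write $\OO$ for
the left or right $B$-module $R/(x_\alpha:\alpha\in\Delta)$ placed at
$S=\emptyset$.

\begin{lem}\label{koszul}
The complex $\mathcal{U}(M)$ computes $\Ext^*_B(\OO,M)$, and $\mathcal{D}(M)$
computes $\Tor_*^B(\OO,M)$.
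\end{lem}

\emph{Proof}. Let $r=1$. The columns of $B$ are $(R,R)$ and $(xR,R)$. Right
multiplication by $u$ embeds the second in the first, with quotient $\OO$. The
rows are $(R,xR)$ and $(R,R)$. Left multiplication by $d$ embeds the second in
the first, again with quotient $\OO$. In general $B$ is the completed tensor
product of $r$ such algebras, and we take the tensor products of these
projective resolutions. $\qedsymbol$

\medskip

The same tensor decomposition describes the simple constituents of
$M\otimes\bar\Q_\ell$. On such a constituent each $x_\alpha$ acts by a scalar
$\xi_\alpha$, which we may assume lies in $\varpi\OO$. Put
$Z=\{\alpha:\xi_\alpha=0\}$. For $\alpha\notin Z$, the $\alpha$-th factor of
$B$ specializes to a matrix algebra. For $\alpha\in Z$ its specialization has
two simple modules, both of dimension one. Hence the constituent is
$N(\xi,\epsilon)\otimes\bar\Q_\ell$ for a unique $\epsilon\subset Z$, where
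$$
N(\xi,\epsilon)_S=\begin{cases}\OO&\text{if }S\cap Z=\epsilon,\\
0&\text{otherwise,}\end{cases}
$$
with $(u_\alpha,d_\alpha)=(1,\xi_\alpha)$ for $\alpha\notin Z$. We say it has
\emph{type} $(Z,\epsilon)$.

\subsection{The Torsion Identity}

We call a cube $M$ \emph{exact} if it is free over $\OO$, the module
$M\otimes\bar\Q_\ell$ is semisimple, and both $\mathcal{U}(M)$ and
$\mathcal{D}(M)$ are acyclic.

\begin{lem}\label{torsion}
An exact cube has no constituent with $Z=\Delta$. Moreover
$$
\sum(-1)^{|\epsilon|}\,\val(\xi_\beta)=0,
$$
where the sum runs, with multiplicity, over the constituents with $|Z|=r-1$,
and $\beta$ denotes the element of $\Delta\smallsetminus Z$. Each
$\val(\xi_\beta)$ is positive.
\end{lem}

\emph{Proof}. If $Z=\Delta$, the complex $\mathcal{U}(N(\xi,\epsilon))$ has a
single nonzero term. By semisimplicity, such a constituent cannot occur.

For a cube $N$ such that both complexes have finite homology, put
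$$
\delta(N)=\sum_i(-1)^i\big(\len\,H_i(\mathcal{D}(N))-\len\,H^i(\mathcal{U}(N))\big).
$$
This is additive in short exact sequences. It vanishes when $N$ is finite,
because the two complexes have the same terms. Hence it depends only on
$N[1/\ell]$. For an exact cube $M$ we get
$0=\delta(M)=\sum\delta(N(\xi,\epsilon))$, summed over all constituents.

Let $N=N(\xi,\epsilon)$ with $Z\neq\Delta$. Then $\mathcal{U}(N)$ is acyclic,
since some $u_\alpha$ is the identity. The complex $\mathcal{D}(N)$ is the
Koszul complex of the nonzero elements $\xi_\alpha$, $\alpha\notin Z$, shifted
by $|\epsilon|$. If there is one such element,
$\delta(N)=(-1)^{|\epsilon|}\val(\xi_\beta)$. If there are at least two,
$\mathcal{D}(N)$ is the cone of an endomorphism of a complex with finite
homology, so $\delta(N)=0$. $\qedsymbol$

\section{The Iwahori--Hecke Algebra near the Trivial Representation}

In this section we assume (B), and identify cubes with modules over a
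completed Hecke algebra. The structure involved is familiar from the regular
principal series; compare [Rod], and [Yan] for $\GL(n)$. We prove the integral
form that we need.

\subsection{The Completed Algebra}

Let $\HH$ be the Hecke algebra of $(G_w^0,I)$ over $\OO$. It is the
Iwahori--Hecke algebra of the affine Weyl group, and it has the trivial
character $T_s\mapsto q$ and the sign character $T_s\mapsto-1$. Fix a
hyperspecial subgroup $K_w\supset I$. Let $W$ be the Weyl group, $\Phi$ the
root system of the dual group, and $\Delta$ its set of simple roots.

We use Bernstein's presentation [Lus, \S3]. There is a Laurent polynomial
subalgebra $\Theta$, with basis $\theta_\mu$ for $\mu\in\Z\Phi$, such that
$\HH=\bigoplus_{y\in W}T_y\Theta$. The center of $\HH$ is $\Theta^W$. For
$s=s_\alpha$ with $\alpha\in\Delta$, the element
$$
\tau_s=T_s-\frac{q-1}{1-\theta_{-\alpha}}
$$
satisfies
\begin{equation}\label{inter}
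\tau_s\theta_\mu=\theta_{s\mu}\tau_s,\qquad
\tau_s^2=\frac{(q-\theta_\alpha)(q-\theta_{-\alpha})}
{(1-\theta_\alpha)(1-\theta_{-\alpha})}.
\end{equation}
The trivial character sends $\theta_\mu$ to $q^{\mathrm{ht}(\mu)}$, and the
sign character sends it to $q^{-\mathrm{ht}(\mu)}$. Let $\n$ be the maximal
ideal of the center given by the trivial character modulo $\varpi$, and let
$\Hh$ be the $\n$-adic completion of $\HH$.

Roots have height at most $h-1$ in absolute value. So (B) implies, for
$\beta\in\Phi$, that
\begin{equation}\label{regular}
q^{\mathrm{ht}(\beta)}\not\equiv1,\qquad\text{and}\qquad
q^{\mathrm{ht}(\beta)}\equiv q\iff\beta\in\Delta\qquad(\text{mod }\ell).
\end{equation}
An element of $W$ fixing the character $\mu\mapsto q^{\mathrm{ht}(\mu)}$
modulo $\ell$ must then preserve $\Delta$, and so is trivial. Hence the
completion $\widehat\Theta$ is a product of local rings, permuted simply
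transitively by $W$. Let $e_y$ be the idempotent of the factor on which
$\theta_{y\mu}$ reduces to $q^{\mathrm{ht}(\mu)}$. The completed center maps
isomorphically onto each factor. We identify it with $R$ by requiring
$x_\alpha e_1=(\theta_\alpha-q)e_1$. Put
$$
S(y)=\{\gamma\in\Delta:y\gamma<0\}.
$$
Every subset of $\Delta$ is of this form, as one sees from the longest
elements of the standard parabolic subgroups of $W$.

\begin{prop}\label{morita}
The $R$-algebra $\Hh$ is isomorphic to the algebra of matrices $(a_{y',y})$,
indexed by $W$, with $a_{y',y}\in x_{S(y)\smallsetminus S(y')}R$. The $e_y$
correspond to the diagonal idempotents. In particular $\Hh$ is Morita
equivalent to $B$, and a module $M$ corresponds to the cube with
$M_{S(y)}=e_yM$.
\end{prop}

\emph{Proof}. By (\ref{regular}), each $\tau_s$ lies in $\Hh$, and
$\tau_se_y=e_{sy}\tau_s$. For $z\in W$, let $\tau_z$ be the product of the
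$\tau_s$ along a reduced word. The $\tau_z$ are unitriangular with respect to
the $T_z$, so they form a basis of $\Hh$ over $\widehat\Theta$. Thus
$e_{zy}\Hh e_y$ is free of rank one over $R$, with generator $\tau_ze_y$,
whichever reduced word was chosen.

By (\ref{inter}) and (\ref{regular}), $\tau_{s_\alpha}^2e_y$ is a unit multiple
of $x_\gamma e_y$ if $y\gamma=\pm\alpha$ for some $\gamma\in\Delta$. Otherwise
it is a unit multiple of $e_y$. In the first case $S(y)$ and $S(s_\alpha y)$
differ by $\gamma$, and in the second they are equal.

Let $\Hh$ act on $\Hh e_1$, which has the $R$-basis $g_y=\tau_ye_1$. Up to
units of $R$,
$$
\tau_sg_y=x_{S(y)\smallsetminus S(sy)}\,g_{sy}.
$$
Indeed, if $sy>y$ then $S(y)\subset S(sy)$ and both sides are generators. If
$sy<y$, write $g_y$ as a unit times $\tau_sg_{sy}$ and use the formula for
$\tau_s^2$. A root changes sign at most once when the letters of a reduced
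word are applied to it in turn. Therefore
$\tau_zg_y=x_{S(y)\smallsetminus S(zy)}\,g_{zy}$, up to a unit, for every $z$.
So the action is faithful and has the stated image. $\qedsymbol$

\medskip

From now on we regard $\Hh$-modules which are finite over $\OO$ as cubes. The
trivial character is the cube $\OO$, and the sign character is concentrated at
$S=\Delta$.

\subsection{Unramified and Generic Representations}

The index of $I$ in a parahoric subgroup is a product of numbers
$(q^k-1)/(q-1)$ with $k\leq h$, so it is a unit. Let $e^+$ and $e^-$ be the
idempotents of the trivial and sign characters of the finite Hecke algebra of
$K_w$. The modules $\Hh e^\pm$ are projective of rank $|W|$ over $R$, hence
indecomposable. They map onto the trivial and sign characters of $\Hh$
respectively. Consequently there are functorial isomorphisms
$$
e^+M\simeq M_\emptyset,\qquad e^-M\simeq M_\Delta.
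$$
The same holds for any other hyperspecial subgroup containing $I$.

Let $\pi_w$ be irreducible with $\pi_w\equiv\one$. Then $\pi_w^I$ is a direct
sum of simple $\HH$-modules with the same central character, and they are
conjugate under the normalizer of $I$. It is known that $\pi_w$ is generic,
for some Whittaker datum, exactly when $e^-\pi_w^I\neq0$ for some hyperspecial
subgroup containing $I$ [CS]. If $(Z,\epsilon)$ is the type of any one
constituent, we conclude that
\begin{equation}\label{dict}
\pi_w\text{ is unramified}\iff\epsilon=\emptyset,\qquad
\pi_w\text{ is generic}\iff\epsilon=Z.
\end{equation}
Suppose $\pi_w$ is a constituent of one of the induced representations in
Theorem \ref{corank}. Its central character is the $W$-orbit of a character of
$\Theta$ taking the value $q$ on $\theta_\beta$ for at least $r-1$ roots
$\beta$. For the member of the orbit which belongs to $e_1$, these roots are
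simple by (\ref{regular}). So in this case $|Z|\geq r-1$.

\subsection{Cohomology and Duality}

Let $\sigma$ run over the nonempty faces of the chamber fixed by $I$. Let
$P_\sigma\subset G_w^0$ be the corresponding parahoric subgroup, and let
$e_\sigma\in\HH$ be its idempotent. For a cube $M$, the inclusions make the
modules $\bigoplus_{\dim\sigma=i}e_\sigma M$ into a cochain complex $C(M)$.

On any Hecke algebra we put $\phi^\vee(g)=\phi(g^{-1})$. This anti-involution
preserves the trivial character of $\HH$, so it extends to $\Hh$. It makes
$M^\vee=\Hom_\OO(M,\OO)$ into a cube.

\begin{lem}\label{dual}
Let $M$ be a cube which is free over $\OO$.
\begin{itemize}
\item[(i)] $C(M)$ is acyclic if and only if $\mathcal{U}(M)$ is.
\item[(ii)] $C(M^\vee)$ is acyclic if and only if $\mathcal{D}(M)$ is.
\item[(iii)] If $-1\in W$, $M\simeq M^\vee$ and $M_\emptyset\neq0$, then no map
$u_\alpha:M_\emptyset\to M_{\{\alpha\}}$ is bijective.
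\end{itemize}
\end{lem}

\emph{Proof}. The chain complex of $\BB$ is a resolution of $\OO$, and the
pro-order of $I$ is prime to $\ell$. Taking $I$-invariants and completing, we
get a projective resolution $Q$ of the trivial $\Hh$-module, with terms
$\bigoplus_\sigma\Hh e_\sigma$. We have $C(M)\simeq\Hom_{\Hh}(Q,M)$. If $Q'$
is the complex of right modules obtained from $Q$ through $\vee$, then
$C(M^\vee)$ is the $\OO$-dual of $Q'\otimes_{\Hh}M$. Now (i) and (ii) follow
from Lemma \ref{koszul}.

If $-1\in W$, every double coset of $K_w$ in $G_w^0$ is its own inverse. The
center of $\HH$ embeds in the spherical Hecke algebra, so $\vee$ is
$R$-linear. The primitive idempotent $e_1^\vee$ acts nontrivially on the
trivial module, hence is conjugate to $e_1$. By Proposition \ref{morita},
$e_1\Hh e_y\Hh e_1=x_{S(y)}Re_1$. This ideal determines $S(y)$, and hence the
conjugacy class of $e_y$. It follows that $e_y^\vee$ is conjugate to $e_y$ for
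all $y$. Thus $(M^\vee)_S\simeq(M_S)^\vee$. As $\vee$ carries generators to
generators, the map $u_\alpha$ on $(M^\vee)_\emptyset$ is a unit times the
transpose of $d_\alpha:M_{\{\alpha\}}\to M_\emptyset$. If $M\simeq M^\vee$ and
$u_\alpha$ is bijective, then so is $d_\alpha$. Hence $x_\alpha$ is invertible
on $M_\emptyset$, which forces $M_\emptyset=0$. $\qedsymbol$

\section{Algebraic Modular Forms}

\subsection{Weights and Pairings}

Our assumption at infinity implies that $G^{\der}(F_\infty)$ is compact, and
that $G(F)$ is discrete and cocompact in $G(\A^\infty)$. The rational points
of $G/G^{\der}$ are discrete as well. Let $V$ be a $K_\ell$-stable
$\OO$-lattice in an irreducible algebraic representation of
$\mathrm{Res}_{F/\Q}G$. For a compact open $J\subset G_w$ and $K=JK^w$, put
$$
\AF(K,V)=\{f:G(F)\backslash G(\A^\infty)\to V\ :\
f(gk)=k_\ell^{-1}f(g)\text{ for }k\in K\}.
$$
Then $\AF(K,V)\otimes\C=\bigoplus m(\pi)\pi^K$, the sum being over the
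automorphic $\pi$ such that $\pi_\infty$ is dual to $V$ [Gro]. The finite
groups $G(F)\cap gKg^{-1}$ have order prime to $\ell$. So $\AF(K,V)$ commutes
with reduction modulo $\varpi$, and the formula
$$
\la f,f'\ra=\sum_{g\in G(F)\backslash G(\A^\infty)/K}
|G(F)\cap gKg^{-1}|^{-1}\,(f(g),f'(g))
$$
defines a perfect pairing between $\AF(K,V)$ and $\AF(K,V^\vee)$. The adjoint
of a Hecke operator $\phi$ away from $\ell$ is $\phi^\vee$.

Let $\T$ be a commutative $\vee$-stable subalgebra of the $\OO$-Hecke algebra
of $K^{w,\ell}$, containing the center. Until section 6.2 one may take $\T$ to
be the center. Let $\m\subset\T$ be a maximal ideal with residue field $\F$,
and let $\m^\vee$ be its image under $\vee$.

\subsection{The Complex of Degeneracy Maps}

Without assuming (B), we can form the complex $C(K^w,V)$ with terms
$$
C^i(K^w,V)=\bigoplus_{\dim\sigma=i}\AF(P_\sigma K^w,V),\qquad 0\leq i\leq r.
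$$
Its differential is the alternating sum of the inclusions. For $V=\OO$ it is
the cochain complex of $X(K_\ell)$. If the $g_j$ represent
$G(F)\backslash G(\A^\infty)/G_w^0K^w$, then
$$
X(K_\ell)=\bigsqcup_j\Gamma_j\backslash\BB,\qquad
\Gamma_j=G(F)\cap g_jG_w^0K^wg_j^{-1}.
$$
By $\ell$-neatness, $C(K^w,\F)$ computes $\bigoplus_jH^*(\Gamma_j,\F)$. For
the same reason, if $K'\subset K^w$ is open and normal, then $C(K',\F)$ is a
complex of projective $\F[K^w/K']$-modules.

Over $\C$, the top cohomology of $C(K^w,\OO)$ is identified with the
orthogonal complement of the forms of level $P_\sigma K^w$, $P_\sigma\neq I$.
This is the subspace of $\AF(IK^w,\C)$ on which $\HH$ acts by the sign
character. The representations contributing to it are those which are
Steinberg at $w$ [Bor]. The subspace is defined over $\Q$, where the pairing
is positive definite. Therefore $\m$ occurs in it if and only if $\m^\vee$
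does.

\begin{df}
We say $\m$ has a \emph{Steinberg lift of level $K^w$} if it occurs in this
subspace. We say $\m$ has a \emph{Steinberg lift} if it has one of level
$UK^{w,\ell}$ for some open $U\subset K_\ell$.
\end{df}

\section{The Ihara Lemma}

In this section $G=G^{\der}$, and (B) is not assumed. We write
$F_\ell=F\otimes\Q_\ell$.

\subsection{Splitting Fields}

\begin{lem}\label{split}
Hypothesis (E) holds if $G$ is an inner form of a split group, or the special
unitary group of a hermitian space.
\end{lem}

\emph{Proof}. Let $G$ be an inner form of the split group $G_0$. A compact
real form is inner only if $-1\in W$, so the center of $G_0$ is $\mu_2^k$ for
some $k$. The class of $G$ in $H^1(F,G_0^{\mathrm{ad}})$ maps to $k$ classes of
quaternion algebras, all split at $w$. Choose $E$ totally imaginary, split at
$w$, and non-split wherever one of these algebras ramifies. Over $E$, the
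class of $G$ lifts to $H^1(E,G_0)$. This set is trivial by the Hasse principle
[PlR, Theorem 6.6].

For a hermitian space of dimension at least $3$ over $E$, the group splits
over $E$, and $w$ splits in $E$ because $G_w$ is split. Dimension $2$ belongs
to the first case. $\qedsymbol$

\subsection{Codimension}

Let $U$ be a compact $\ell$-adic Lie group of dimension $d$. The ring
$\F[[U]]$ is noetherian. The \emph{codimension} of a finitely generated right
module $N$ is
$$
j(N)=\min\{i:\Ext^i(N,\F[[U]])\neq0\},
$$
with $j(0)=\infty$. It is unchanged by restriction to an open subgroup. If $U$
is uniform, the graded ring of $\F[[U]]$ for its maximal ideal is a polynomial
ring in $d$ variables, and $j(N)=d-\dim\mathrm{gr}\,N$. For these facts see
[AB]. We use the following standard consequences.

\begin{itemize}
\item In a short exact sequence, the codimension of the middle term is the
minimum of the other two.
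\item Induction from a closed subgroup is faithfully flat and preserves
codimension.
\item Codimensions add under completed tensor products over $\F$, for a
product of groups.
\item Let $U$ be uniform, $U_n=U^{\ell^n}$ and $N\neq0$. Then the coinvariants
satisfy $\dim_\F N_{U_n}\geq c\,\ell^{n(d-j(N))}$ for some $c>0$. Indeed,
$U_n-1$ lies in the $\ell^n$-th power of the maximal ideal.
\end{itemize}

For a subgroup $\Gamma\subset U$ of type $FP_\infty$, put
$$
c_i(\Gamma)=j\big(H_i(\Gamma,\F[[U]])\big).
$$
Replacing $U$ by the closure of $\Gamma$ does not change this number. By
Shapiro's lemma, neither does replacing $\Gamma$ by its intersection with an
open subgroup of $U$. If $\Gamma'$ is normal of finite index in $\Gamma$, the
Hochschild--Serre spectral sequence gives
\begin{equation}\label{HS}
c_i(\Gamma)\geq\min_{b\leq i}c_b(\Gamma').
\end{equation}
All the groups below are $S$-arithmetic subgroups of reductive groups, hence
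of type $FP_\infty$. We can now state the Ihara lemma.

\begin{thm}\label{codim}
Assume (E), and let $\Gamma=G(F)\cap G_wK^w$, viewed as a subgroup of
$K_\ell$. Then
$$
c_i(\Gamma)\geq r-i+1\qquad\text{for }0\leq i<r.
$$
\end{thm}

\subsection{Classes with a Semisimple Stabilizer}

Let $\g$ be the Lie algebra of $G(F_\ell)$, of dimension $d$ over $\Q_\ell$.
We may shrink $K_\ell$ to a uniform group $U=\exp\LL$, where $\LL\subset\g$ is
a small lattice. Then $U_n=\exp(\ell^n\LL)$. Let $\|\cdot\|$ be the norm on
$\g$ with unit ball $\LL$ and nonzero values in $\ell^\Z$.

Put $\tilde H_i=H_i(\Gamma,\F[[U]])$ and
$\Gamma^+=G(F)\cap G_wG(F_\ell)K^{w,\ell}$. By strong approximation,
$\Gamma^+$ is dense in $G(F_\ell)$. Hence
$$
\tilde H_i=\varprojlim_{U'}H_i(\Gamma^+,\F[G(F_\ell)/U']),
$$
where $U'$ runs over the compact open subgroups. Right translation therefore
extends the action of $U$ on $\tilde H_i$ to an action of $G(F_\ell)$ by
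continuous automorphisms.

\begin{lem}\label{skew}
Suppose $G$ is isotropic at every place above $\ell$. Let $N\subset\tilde H_i$
be the submodule generated by all classes which are fixed by some semisimple
element of $U$ of infinite order. Then $j(N)\geq2$.
\end{lem}

\emph{Proof}. Any conjugate of an element of $U$ has a power in $U$. So the
generating set is stable under $G(F_\ell)$, and so is its closed span $N$.
Choose finitely many generators of $N$ from this set, fixed respectively by
$\exp X_1,\dots,\exp X_m$. The $X_a\in\LL$ are nonzero and semisimple. Put
$Z_a=\exp(\Z_\ell X_a)$.

Fix $g\in G(F_\ell)$. For large $n$ the group $U'=gU_ng^{-1}$ lies in $U$, and
has index $\ell^{nd}$ by unimodularity. Translation by $g$ gives
$$
\dim N_{U_n}=\dim N_{U'}\leq\sum_a|Z_a\backslash U/U'|.
$$
Since $\mathrm{ad}(X_a)$ has a nonzero eigenvalue, the norms of the conjugates
of $X_a$ are bounded below by a positive constant. For $k\in U$ and
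$b\in\Z_\ell$, the element $\exp(bX_a)$ fixes the coset $kU'$ exactly when
$b\,\Ad(kg)^{-1}X_a\in\ell^n\LL$. So for large $n$ the $Z_a$-orbit of $kU'$ has
$\ell^n\|\Ad(kg)^{-1}X_a\|$ elements. Counting orbits, we find
\begin{equation}\label{count}
\limsup_{n\to\infty}\frac{\dim N_{U_n}}{\ell^{n(d-1)}}
\leq\sum_a\int_U\frac{dk}{\|\Ad(g^{-1})\Ad(k^{-1})X_a\|},
\end{equation}
where $U$ has volume one. The integrands are bounded independently of $g$.

For each $v|\ell$ choose a nontrivial cocharacter $\mu_v$ of $G$ over $F_v$,
and let $t=(\mu_v(\ell))_v$. Consider the projection of $\g$ onto the sum of
the eigenspaces which $\Ad(t^{-1})$ expands. It is nonzero on each factor
$\g_v$, and the adjoint representation on $\g_v$ is irreducible. So the
projection of $\Ad(k^{-1})X_a$ is a nonzero polynomial function of $k$, and it
vanishes only on a set of measure zero.

Now take $g=t^b$ and let $b\to\infty$. The integrands tend to zero almost
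everywhere, so the right side of (\ref{count}) tends to zero. The left side
does not involve $g$, and must vanish. This gives $j(N)\geq2$. $\qedsymbol$

\subsection{Proof of Theorem \ref{codim}}

We use induction on $r$, keeping $E$ and $w$ fixed. If $r=1$, then $\Gamma$ is
dense in $U$, so $\tilde H_0=\F$ has codimension $d\geq3$. Let $r\geq2$. An
anisotropic simply connected absolutely simple group over a $p$-adic field is
$\SL_1(D)$ for a division algebra $D$. It splits over a quadratic extension
only if it has absolute rank one. Thus $G$ is isotropic above $\ell$, and
Lemma \ref{skew} applies.

\medskip

\emph{The stabilizers}. Let $P$ be a proper parabolic subgroup of $G_E$, of
corank $k$, and let $\bar P$ be its conjugate over $F$. The group
$L=P\cap\bar P$ is defined over $F$, and it contains a maximal $F$-torus $T$
of $G$. As $T$ is compact at infinity, complex conjugation acts on its
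characters by $-1$. It follows that $\bar P$ is opposite to $P$, and that
$L_E$ is a Levi factor of $P$.

It also follows that complex conjugation preserves each simple factor of the
split group $L_E^{\der}$. So $L^{\der}$, which is simply connected, is a
product of absolutely almost simple $F$-groups $H_a$. They are compact at
infinity and split over $E$, and their ranks $r_a$ add up to $r-k$. The
connected center $Z_L$ splits over $E$, and conjugation acts on its characters
by $-1$. Hence $Z_L$ is a product of $k$ copies of the norm one torus of
$E/F$. Since $w$ splits in $E$, the $w$-units of that torus form a group of
rank one.

Put $\Gamma_P=\Gamma\cap P(E)=\Gamma\cap L(F)$. We claim that
\begin{equation}\label{levi}
c_b(\Gamma_P)\geq r-b+1\quad\text{for }b<r-k,\qquad\text{and}\qquad
c_{r-k}(\Gamma_P)\geq k.
\end{equation}
Let $\Gamma_Z=\Gamma\cap Z_L(F)$ and $\Gamma_a=\Gamma\cap H_a(F)$. As $\Gamma$
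is torsion-free, these groups generate their direct product $\Gamma'$. It is
normal in $\Gamma_P$. It has finite index, because isogenies preserve
$S$-arithmetic subgroups.

We have $\Gamma_Z\simeq\Z^k$. It meets each of the $k$ factors of $Z_L$ in an
infinite group, so its closure is $\Z_\ell^k$. The homology of $\Z^k$ with
coefficients in $\F[[\Z_\ell^k]]$ is $\F$, in degree zero, and has codimension
$k$. By the K\"unneth formula,
$$
c_b(\Gamma')=k+\min\Big\{\sum_ac_{b_a}(\Gamma_a):\sum_ab_a=b\Big\}.
$$
We always have $c_{b_a}(\Gamma_a)\geq r_a-b_a$, and by induction the inequality
is strict when $b_a<r_a$. If $b<r-k$, this happens for some $a$. This proves
(\ref{levi}) for $\Gamma'$, and (\ref{HS}) gives it for $\Gamma_P$.

\medskip

\emph{The spectral sequence}. Let $\mathcal{T}$ be the Tits building of
$G(E)$. Its $p$-simplices are the parabolic subgroups of corank $p+1$, and
$\Gamma$ acts on it preserving types. By the Solomon--Tits theorem,
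$\mathcal{T}$ is $(r-2)$-connected. Hence the map from equivariant homology
$$
H_i^\Gamma(\mathcal{T},\F[[U]])\longrightarrow\tilde H_i
$$
is surjective for $i\leq r-1$. Filter the source by the skeleta of
$\mathcal{T}$. We obtain a finite filtration of $\tilde H_i$ by
$\F[[U]]$-submodules, whose $p$-th graded piece is a subquotient of
$$
E^1_{p,i-p}=\bigoplus_{P}H_{i-p}(\Gamma_P,\F[[U]]).
$$
Here $P$ runs over the $\Gamma$-orbits of corank $k=p+1$. The piece is finitely
generated, so it is a subquotient of a finite partial sum.

If $i\leq r-2$, then $i-p<r-k$. By (\ref{levi}) the $p$-th piece has
codimension at least $r-i+p+1$, as required.

If $i=r-1$, the $p$-th piece has codimension at least $p+1$. This suffices
unless $p=0$. The piece with $p=0$ is a submodule of $\tilde H_{r-1}$, namely
the image of $E^1_{0,r-1}$. Let $P$ be maximal, and let $U_P$ be the closure of
$\Gamma_P$. Then $H_{r-1}(\Gamma_P,\F[[U]])$ is generated by
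$H_{r-1}(\Gamma_P,\F[[U_P]])$. Take $z\neq1$ in $\Gamma_Z$. Right and left
multiplication by $z$ agree on $\F[[U_P]]$, and a central element of a group
acts trivially on its homology. So these generators are fixed by $z$, which is
semisimple of infinite order. By Lemma \ref{skew}, this piece has codimension
at least $2$. $\qedsymbol$

\section{End of the Proof}

We return to a reductive $G$.

\subsection{Lifting to Characteristic Zero}

A Steinberg lift gives a nonzero class in $H^r(X(U),\F)_\m$ for some $U$. The
other implication in Theorem \ref{lift} is the case $V=\OO$ of the next
result, applied with each $U$ in place of $K_\ell$.

\begin{thm}\label{acyclic}
Assume (E). If $\m$ has no Steinberg lift, then $C(K^w,V)_\m$ is acyclic for
every $V$.
\end{thm}

\emph{Proof}. Choose a uniform open normal subgroup $U\subset K_\ell$ which
acts trivially on $V/\varpi$ and has torsion-free image in
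$(G/G^{\der})(F_\ell)$. Form the groups $\Gamma_j$ at level $UK^{w,\ell}$.
They are torsion-free, and their images in $G/G^{\der}$ are finite and
torsion-free. So they are subgroups of $G^{\der}(F)$ of the kind considered in
Theorem \ref{codim}. We embed $\Gamma_j$ in $U$ by conjugating by $g_j$.

Put $\Lambda=\OO[[U]]$. The inverse limit of the chain complexes of the
$X(U_n)$ is
$$
\bigoplus_jC_*(\BB,\OO)\otimes_{\OO[\Gamma_j]}\Lambda.
$$
The algebra $\T$ acts on each of these chain complexes by transposition. The
limit of their $\m$-parts is a direct summand $Q$. It is a complex of finite
free $\Lambda$-modules in degrees $0,\dots,r$. Put $\bar Q=Q/\varpi$. By
Theorem \ref{codim},
\begin{equation}\label{strict}
j(H_i(\bar Q))>r-i
\end{equation}
for $i<r$.

We check (\ref{strict}) for $i=r$. For $i<r$, the module $H_i(Q)/\varpi$
embeds in the torsion module $H_i(\bar Q)$, so $H_i(Q)$ has rank zero over
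$\Lambda$. The groups $H_r(X(U_n),\OO)_\m$ are free over $\OO$, being in the
top degree. They vanish, since there is no Steinberg lift. Thus $H_r(Q)=0$,
and the alternating sum of the ranks of the $Q_i$ is zero. Computing the same
sum for $\bar Q$ shows that $H_r(\bar Q)$ is torsion, as claimed.

Now use the spectral sequence
$$
\Ext^p(H_i(\bar Q),\F[[U]])\Longrightarrow
H^{p+i}\big(\Hom(\bar Q,\F[[U]])\big).
$$
By (\ref{strict}), the left side vanishes when $p+i\leq r$. The dual complex
lives in degrees at most $r$, so it is acyclic. It is then contractible, and
so is $\bar Q$.

Taking $U$-coinvariants and dualizing, we see that $C(UK^{w,\ell},\F)_\m$ is
acyclic. It is a bounded complex of projective $\F[K_\ell/U]$-modules, so it
is equivariantly contractible. Tensoring with $V/\varpi$ and taking invariants
shows that $C(K^w,V/\varpi)_\m$ is acyclic. Nakayama's lemma finishes the
proof. $\qedsymbol$

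\subsection{Proof of Theorem \ref{corank}}

Let $V$ be a lattice in the dual of $\pi_\infty$, and let $\m$ be the maximal
ideal attached to $\pi$. If $\m$ has a Steinberg lift, both (a) and (b) hold.
Suppose it has none. Then neither has $\m^\vee$. Consider the cube
$$
M=\AF(IK^w,V)_{\m,\n},\qquad\text{with dual}\qquad
M^\vee=\AF(IK^w,V^\vee)_{\m^\vee,\n}.
$$
The complexes $C(M)$ and $C(M^\vee)$ are direct summands of $C(K^w,V)_\m$ and
$C(K^w,V^\vee)_{\m^\vee}$. They are acyclic by Theorem \ref{acyclic}. By Lemma
\ref{dual}, the cube $M$ is exact.

The constituents of $M$ are those of the modules $\pi_w'^{\,I}$, where
$\pi'\equiv\pi$ has the same weight and level as $\pi$, and $\pi'_w\equiv\one$.
By section 2.2, a constituent coming from $\pi$ has $|Z|\geq r-1$. So it has
$|Z|=r-1$, by Lemma \ref{torsion}, and it contributes a nonzero term to the
identity in that lemma.

In case (a), every constituent has $\epsilon=Z$, by (\ref{dict}). All terms of
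the identity then have the sign $(-1)^{r-1}$. This is a contradiction.

In case (b), the constituents coming from $\pi$ have $\epsilon=\emptyset$, and
give positive terms. Some other constituent must therefore have $|Z|=r-1$ and
$|\epsilon|$ odd. It comes from an automorphic $\tilde\pi\equiv\pi$, and
$\tilde\pi_w$ is ramified by (\ref{dict}). $\qedsymbol$

\section{Applications}

\subsection{The Rank Two Situation}

In sections 6.1 and 6.2, $G^{\der}$ has type $B_2$ or $G_2$, and $V=\OO$. Here
we can avoid raising the level at $\ell$ by means of the congruence subgroup
property, which is also the basis of Ihara's original lemma. We use it in the
following form:

\medskip

\emph{Every subgroup of finite index in $G^{\der}(F)\cap G_wK^w$ is a
congruence subgroup.}

\medskip

Indeed, for these types, and $S=\infty\cup\{w\}$ of rank two, the congruence
kernel is central, by work of Kneser, Rapinchuk and Tomanov; see [PlR, Chapter
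9]. It is then dual to the metaplectic kernel. The latter is trivial, because
$S$ contains a finite place where the group is isotropic [PrR].

\begin{df}
We call $\m$ \emph{non-abelian} if there are a place $v\nmid w\ell$ with $K_v$
hyperspecial, and a spherical Hecke operator $t$ supported on $K_vG_v^{\der}$,
such that $t-\deg(t)\notin\m$.
\end{df}

This is a variant of the notion in [So1]. It holds for $\m$ if and only if it
holds for $\m^\vee$.

\begin{lem}\label{csp}
If $\m$ is non-abelian and has no Steinberg lift of level $K^w$, then
$C(K^w,\OO)_\m$ is acyclic.
\end{lem}

\emph{Proof}. Write $H^i(K')$ for the cohomology of $C(K',\F)$. By strong
approximation, the elements of $H^0(K')$ are functions invariant under
$G^{\der}(\A^\infty)$. So $t$ acts on $H^0(K')$ by its degree whenever
$K'_v=K_v$.

A class in $H^1(K^w)$ is a family of homomorphisms $\Gamma_j\to\F$. By the
congruence subgroup property, the restriction of each to
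$\Gamma_j\cap G^{\der}(F)$ extends continuously to the closure of this group
in $G^{\der}(\A^{\infty,w})$. The closure has a hyperspecial subgroup of
$G_v^{\der}$ as a factor. This factor is generated by pro-$p$ subgroups, where
$v|p$, so the extension is trivial on it.

Hence there is an open normal subgroup $K'\subset K^w$, with $K'_v=K_v$, such
that the map $H^1(K^w)\to H^1(K')$ is zero. Here we take $K'$ small enough
that its arithmetic groups lie in $G^{\der}(F)$. The inflation--restriction
sequence identifies $H^1(K^w)$ with $H^1(K^w/K',H^0(K'))$, compatibly with
$t$. So $t$ acts on $H^1(K^w)$ by its degree.

It follows that $H^0(K^w)_\m=H^1(K^w)_\m=0$. Thus $C(K^w,\OO)_\m$ has
cohomology only in degree $2$, and this is free over $\OO$. It vanishes when
there is no Steinberg lift of level $K^w$. $\qedsymbol$

\subsection{$G_2$ and $\GSp(4)$}

Theorem \ref{ribet} is deduced from the following more precise statement.

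\begin{thm}\label{precise}
Assume (B), and let $K=K_wK^w$ with $K_w$ hyperspecial. Let $\m=\m^\vee$ be
non-abelian, and suppose that
\begin{itemize}
\item the subspace of $\AF(K,\F)$ killed by $\m$ and $\n$ has dimension one,
\item every automorphic representation contributing to $\AF(K,\OO)_{\m,\n}$ is
generic at $w$.
\end{itemize}
Then $\m$ has a Steinberg lift of level $K^w$.
\end{thm}

\emph{Proof}. Suppose not. The cube $M=\AF(IK^w,\OO)_{\m,\n}$ is self-dual. It
is exact by Lemmas \ref{csp} and \ref{dual}. By (\ref{dict}) and the second
hypothesis, a constituent with $\epsilon=\emptyset$ has $Z=\emptyset$. So every
term in the identity of Lemma \ref{torsion} has $|\epsilon|=1$, and the sum
must be empty. Hence all constituents have $Z=\emptyset$, and the four modules
$M_S$ have the same rank.

The complex $\mathcal{U}(M)$ remains acyclic modulo $\varpi$. So one of the
two maps
$$
u_\alpha:M_\emptyset/\varpi\longrightarrow M_{\{\alpha\}}/\varpi
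$$
is nonzero on the line killed by $\m$ and $\n$. A nonzero kernel would be
stable under $\T$ and $R$, and would contain this line. So the map is
injective. As the ranks are equal, $u_\alpha:M_\emptyset\to M_{\{\alpha\}}$ is
bijective. Since $-1\in W$, this contradicts Lemma \ref{dual}(iii).
$\qedsymbol$

\medskip

\emph{Proof of Theorem \ref{ribet}}. We may assume $\pi$ is not
one-dimensional. Since $\pi$ is self-dual, the pairing is non-degenerate on
the subspace $\pi^K\subset\AF(K,\C)$, which is defined over $\bar\Q$. Choose a
$\bar\Q$-valued $f\in\pi^K$ with $\la f,f\ra\neq0$.

The full Hecke algebra of $K$ acts semisimply on $\AF(K,\bar\Q)$, and $\pi^K$
occurs once. By the density theorem, the orthogonal projection onto $\bar\Q f$
is induced by an element $t_0$ of this algebra. It is then also induced by
$t_1=(t_0+t_0^\vee)/2$. Let $\Sigma$ be a finite set of finite places such
that $t_1$ belongs to the Hecke algebra at $\Sigma$. We include in $\Sigma$ a
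place $v$ where $K_v$ is hyperspecial.

Let $u\in\Sigma$ be a place where $K_u$ is hyperspecial. By strong
approximation, $\pi_u$ is not one-dimensional. So some integral spherical
operator $t_u$, supported on $K_uG_u^{\der}$, has an eigenvalue
$a_u\neq\deg(t_u)$ on $f$. We discard the finitely many primes $\ell$ which
\begin{itemize}
\item lie under a place of $\Sigma$, or divide a denominator of $t_1$,
\item divide the norm of one of the numbers $a_u-\deg(t_u)$, or
\item occur as the order of an element of $G(F)$.
\end{itemize}

Let $\ell$ be a remaining prime, and let $w$ be as in the theorem. Then
$w\notin\Sigma$, because $\pi_w\equiv\one$. Let $\T$ be generated by $t_1$ and
the center of the Hecke algebra of $K^{w,\ell}$. Let $\m$ be the maximal ideal
attached to the eigenform $f$. It is non-abelian, by the choice of $v$. Since
$\la f,f\ra\neq0$, the operators $\phi$ and $\phi^\vee$ in $\T$ have the same
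eigenvalue on $f$, so $\m=\m^\vee$. Finally $t_1-1\in\m$, so $\AF(K,\OO)_\m$
has rank one and only $\pi$ contributes to it. Theorem \ref{precise} now
applies. $\qedsymbol$

\medskip

\emph{Remark}. Nothing in the proof requires $\pi$ to be stable. For $\GSp(4)$
it applies equally to endoscopic representations, whose Galois representations
are reducible.

\subsection{Saito--Kurokawa Forms and $\U(3)$}

For non-generic components in rank two, no prime has to be discarded beyond
(B) and $\ell$-neatness, and multiplicities play no role.

\begin{thm}
Let $r=2$, and assume (E) and (B). Let $\pi$ be automorphic, with
$\pi_\infty=\one$ and $\pi^{K^w}\neq0$. Suppose $\pi_w$ is unramified and not
generic, and $\pi_w\equiv\one$ (mod $\lambda$). Then there is an automorphic
$\tilde\pi$ with $\tilde\pi_\infty=\one$ such that
\begin{itemize}
\item $\tilde\pi_w$ is generic, Iwahori-spherical and ramified,
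\item $\tilde\pi\equiv\pi$ (mod $\lambda$).
\end{itemize}
If $G^{\der}$ has type $B_2$ or $G_2$, and the maximal ideal of $\pi$ is
non-abelian, one can also arrange that $\tilde\pi^{K^w}\neq0$.
\end{thm}

\emph{Proof}. A Steinberg lift has the two listed properties. If there is
none, the cube $M=\AF(IK^w,\OO)_{\m,\n}$ is exact, as in section 5.2. Under
the last hypothesis, Lemma \ref{csp} shows that $M$ is exact as soon as there
is no Steinberg lift of level $K^w$.

By (\ref{dict}), the constituents coming from $\pi$ have $\epsilon=\emptyset$
and $Z\neq\emptyset$. Lemma \ref{torsion} then produces a constituent with
$\epsilon=Z$ of size one. It comes from a representation $\tilde\pi$ of level
$K^w$ which is generic and ramified at $w$. $\qedsymbol$

\medskip

In the notation of the tables in [So1], this removes type I from the
conclusions of its theorems on $\U(3)$ and $\GSp(4)$. Those theorems keep a
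fixed vector for a parahoric subgroup larger than $I$. Here $\tilde\pi_w$ is
allowed to be Steinberg, and for $\U(3)$ the level at $\ell$ may grow.

\subsection{Unramified Components in Higher Rank}

Let $r\geq3$, and let $\pi_w$ be unramified and generic. Then $\pi$ does not
enter the identity of Lemma \ref{torsion}, and we cannot prove that it
contributes to the cohomology modulo $\lambda$. By Theorem \ref{lift}, this is
all that is missing. The following condition is sufficient.

\begin{prop}
Assume (E) and (B), and let $K=K_wK^w$ with $K_w$ hyperspecial. Suppose some
$f\in\AF(K,V/\varpi)$, killed by $\m$ and $\n$, is generic at $w$ in the sense
that $e^-\HH f\neq0$. Then $\m$ has a Steinberg lift.
\end{prop}

\emph{Proof}. Let $M=\AF(IK^w,V)_{\m,\n}$, and view $f$ as an element of
$M_\emptyset/\varpi$. The cube it generates is spanned by the vectors
$u_Sf=\big(\prod_{\alpha\in S}u_\alpha\big)f$. By section 2.2, the hypothesis
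says that $u_\Delta f\neq0$. Every $d_\alpha$ kills this vector, because
$x_\alpha f=0$. So $\mathcal{D}(M)$ is not acyclic, and $M$ is not exact. By
the first paragraph of section 5.2, there is a Steinberg lift. $\qedsymbol$

\end{document}
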